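\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title[Sums of squares of linear forms]{Sums of squares of linear forms over real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a real field of finite Pythagoras number $p$. By diagonalization, a totally positive quadratic form of dimension $r$ over $F$ is a sum of $pr$ squares of linear forms. We show that $2r+3p-1$ squares suffice. This determines the Mordell function of $F$ in terms of the length of $F$, with an error less than $3p$, and shows that its rate of growth is either $1$ or $2$. For real function fields in $n$ variables over a henselian valued field with euclidean residue field, we obtain the bound $2r+6n+5$, whereas at least $2r-1$ squares are needed for some forms when $r\leq 2^n$. In particular, for $r\geq 6n+5$, every positive semidefinite $r\times r$ matrix of real polynomials in $n$ variables is a sum of three hermitian squares of matrices of rational functions. The number three is optimal.

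\medskip\noindent
{\sc Classification (MSC 2020):} 11E25, 11E81, 12D15, 12J10
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a real field. We write $\mathsf{S}_m(F)$ for the set of elements of $F^\times$ that are sums of $m$ squares, $\mathsf{S}(F)$ for the union of these sets, and $p(F)=\inf\{m\mid \mathsf{S}_m(F)=\mathsf{S}(F)\}$ for the Pythagoras number. A quadratic form $\varphi\simeq\la a_1,\ldots,a_r\ra$ over $F$ is \emph{totally positive} if $a_1,\ldots,a_r\in\mathsf{S}(F)$. It is then a sum of squares of linear forms, and we denote by $\mu(\varphi)$ the least number of squares required. The \emph{Mordell function} of $F$ is given by
$$g_F(r)=\sup\{\mu(\varphi)\mid \varphi \text{ totally positive of dimension } r\}.$$
Thus $g_F(1)=p(F)$ and $r\leq g_F(r)\leq r\cdot p(F)$.

L.J.~Mordell \cite{Mor32} proved that $g_{\mathbb{Q}}(r)=r+3$. The function $g_F$ and its rate of growth $\lim_{r\to\infty} g_F(r)/r$ were studied for arbitrary fields by R.~Baeza, D.~Leep, M.~O'Ryan and J.P.~Prieto \cite{BLOP}, and later by K.J.~Becher and D.~Leep \cite{BL11}. These works relate $g_F$ to the \emph{length} $\ell(F)$, the least $m$ such that every totally positive form of dimension $m$ over $F$ represents $1$, or $\infty$ if there is no such $m$. If the length is finite, then $g_F(r)=r+\ell(F)-1$ for all large $r$. This says little when $r$ is small compared to $\ell(F)$, and nothing when $\ell(F)=\infty$. In these cases the bounds known to us multiply $r$ by an invariant of the field. For instance, J.F.~Fernando, J.M.~Ruiz and C.~Scheiderer \cite{FRS06} obtained over $k[X]$ the bound $2rs$, where $s$ is the supremum of the levels of the finite nonreal extensions of $k$.

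In this article we show that the Pythagoras number contributes only an additive term. For every real field $F$ with $p(F)<\infty$ and every $r\geq 1$, we prove that
$$g_F(r)\leq 2r+3p(F)-1$$
(Theorem \ref{main}), and we deduce that
$$\bigl|\,g_F(r)-r-\min\{r,\ell(F)-1\}\,\bigr|<3p(F)$$
(Theorem \ref{formula}). Hence the rate of growth of $g_F$ is $1$ if the length is finite, and $2$ otherwise. We also determine $\mu(\varphi)$ for each individual form $\varphi$, with the same error (Theorem \ref{individual}).

We then turn to function fields. For $F=\mathbb{R}(X_1,\ldots,X_n)$, computing $g_F$ is the quantitative form of Hilbert's 17th problem for matrices, whose qualitative form was solved by D.~Gondard and P.~Ribenboim \cite{GR74}. A.~Pfister \cite{Pf67} showed that $p(F)\leq 2^n$, and $p(F)\geq n+2$ for $n\geq 2$ by \cite{CEP71}. Since $\ell(F)\geq 2^n$, both of the bounds $2^nr$ and $r+\ell(F)-1$ for $g_F(r)$ are exponential in $n$. Over the base field $\mathbb{R}(\!(t_1)\!)\ldots(\!(t_m)\!)$, function fields in one variable have Pythagoras number at most $3$ by \cite{BGVG}, and G.~Manzano-Flores \cite{MF22} computed the index of $\mathsf{S}_2(F)$ in $\mathsf{S}(F)$ for such fields. Rational function fields in two variables are treated in \cite{BDGMZ}. We consider any real function field $F$ in $n$ variables over a henselian valued field with euclidean residue field, and we show in Theorem \ref{functionfields} that
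$$g_F(r)\leq 2r+6n+5 \ \text{ for all } r,\qquad g_F(r)\geq 2r-1\ \text{ for } r\leq 2^n.$$
So $g_F(r)$ is asymptotic to $2r$ when $r/n\to\infty$ and $r\leq 2^n$. The case $r=1$ gives a bound for $p(F)$ that is linear in $n$. We do not determine the exact value of $p(\mathbb{R}(X_1,\ldots,X_n))$.

The proofs rest on two facts about sums of squares that are bounded above and below by positive rational numbers. Any finite set of such elements is represented by a single totally positive binary form (Proposition \ref{binary}). Moreover, a totally positive form has a diagonalization in which all but at most $p(F)$ entries are such elements (Proposition \ref{splitting}).

\section{Preliminaries}

All fields have characteristic zero. For $x,y\in F^N$ we write $x\cdot y=\sum_i x_iy_i$ and $|x|^2=x\cdot x$. A regular form is a sum of $m$ squares of linear forms if and only if it is a subform of $m\times\la1\ra$. Besides Witt's Cancellation Theorem and Springer's theory of residue forms, we use the following classical results.

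\begin{itemize}
\item \emph{Pfister forms} \cite[Chap.~X, \S1]{Lam}. If a Pfister form $\pi$ represents $a\neq 0$, then $a\pi\simeq\pi$. An isotropic Pfister form is hyperbolic.
\item \emph{Scharlau's Norm Principle} \cite[Chap.~VII, \S4]{Lam}. Let $L/E$ be a finite field extension, $\varphi$ a regular form over $E$ and $\xi\in L^\times$. If $\xi\varphi_L\simeq\varphi_L$, then $N_{L/E}(\xi)\varphi\simeq\varphi$.
\item \emph{The Substitution Principle} \cite[Chap.~IX, \S1]{Lam}. If a polynomial $f\in E[T_1,\ldots,T_N]$ is a sum of $m$ squares in $E(T_1,\ldots,T_N)$, then $f(t)$ is a sum of $m$ squares in $E$ for every $t\in E^N$.
\end{itemize}
Note also that $\mathsf{S}_2(F)\cdot\mathsf{S}_m(F)=\mathsf{S}_m(F)$ when $m$ is even. The next lemma is a variant of Pfister's result on products of sums of squares \cite{Pf65}.

\begin{lem}\label{product}
Let $k,m\geq 1$ and let $\tau\in F$ be a sum of $m$ squares. Then $\tau(Y_1^2+\cdots+Y_k^2)$ is a sum of $k+m-1$ squares of linear forms over $F$.
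\end{lem}
\begin{proof}
If $h$ is a power of $2$ and $k,m\leq h$, then $h$ squares suffice, because $h\times\la\tau\ra\simeq h\times\la1\ra$ unless $\tau=0$. This settles the case $k=m=1$. In the other cases we use induction on $k+m$. Let $h$ be the power of $2$ with $h<\max\{k,m\}\leq 2h$. If $k,m>h$, then $2h\leq k+m-1$ squares suffice. If $m\leq h<k$, we split the variables into two groups of sizes $h$ and $k-h$. If $k\leq h<m$, we split $\tau$ into a sum of $h$ squares and a sum of $m-h$ squares. In both cases $h+(k+m-h-1)$ squares suffice.
\end{proof}

Our lower bounds come from valuations with nonreal residue field, in the spirit of \cite{BL13}.

\begin{lem}\label{lower}
Let $\varphi$ be a totally positive form of dimension $r$ over a real field $F$. If $\varphi$ is anisotropic over $F(\sqrt{-1})$, then $\mu(\varphi)\geq 2r-1$.
\end{lem}
\begin{proof}
Let $m=\mu(\varphi)$. Over $F(\sqrt{-1})$, the form $m\times\la1\ra$ has a totally isotropic subspace of dimension $\lfloor m/2\rfloor$ and an anisotropic subspace of dimension $r$. They intersect trivially, so $r+\lfloor m/2\rfloor\leq m$.
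\end{proof}

\begin{lem}\label{anisotropic}
Let $F/k$ be a finitely generated field extension of transcendence degree $n$. There is a transcendence basis $x_1,\ldots,x_n$ such that $\bigotimes_{j=1}^n\la1,1+x_j^2\ra$ is anisotropic over $F(\sqrt{-1})$. If $F=k(X_1,\ldots,X_n)$, one can take $x_j=X_j$.
\end{lem}
\begin{proof}
Let $\overline{k}$ be an algebraic closure of $k$ and $i=\sqrt{-1}\in\overline{k}$. Write $F=k(x_1,\ldots,x_n,y)$, where $x_1,\ldots,x_n$ is a transcendence basis and the minimal polynomial of $y$ has coefficients in $k[x_1,\ldots,x_n]$. After translating the $x_j$ by integers, its discriminant does not vanish at $(i,\ldots,i)$. In the rational case no translation is needed. By Hensel's Lemma, $x_j\mapsto i+Z_j$ extends to an embedding of $F(\sqrt{-1})$ into $\overline{k}(\!(Z_1)\!)\ldots(\!(Z_n)\!)$. There $1+x_j^2=Z_j(2i+Z_j)$ lies in the square class of $Z_j$, and $\bigotimes_j\la1,Z_j\ra$ is anisotropic by Springer's Theorem.
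\end{proof}

Let $F$ be a real field. We write $a\preceq b$ if $a\leq b$ holds for every ordering of $F$, or equivalently, if $b-a$ is a sum of squares.

\begin{df}
We denote by $\mathsf{U}(F)$ the set of all $u\in F$ such that $C^{-1}\preceq u\preceq C$ for some positive integer $C$.
\end{df}

These are the totally positive units of the real holomorphy ring of $F$; see \cite{Be82} for this ring and for real places. The rest of this section is needed only in Section \ref{secfunction}.

Given an ordering of a field, the elements that are bounded in absolute value by an integer form a valuation ring with archimedean residue field. This yields the \emph{associated place} $\zeta$, with values in $\mathbb{R}\cup\{\infty\}$. If $\zeta(a)$ is a positive real number, then $a>0$. We say that a real field $K$ has \emph{a single real place} $\lambda$ if $\lambda$ is the associated place of every ordering of $K$. In this case $0<\lambda(a)<\infty$ implies $a\in\mathsf{S}(K)$.

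\begin{ex}\label{bases}
A uniquely ordered field, such as $\mathbb{Q}$ or a real closed field, has a single real place. Now let $K$ carry a henselian valuation $v$, possibly trivial, whose residue field $\kappa_v$ is euclidean. Then $K$ is real, and $p(K)=1$ by Hensel's Lemma. Every ordering of $K$ is compatible with $v$ (see \cite[Section 4.3]{EP}) and induces the unique ordering of $\kappa_v$. Hence $K$ has a single real place. This applies to $K=\mathbb{R}(\!(t_1)\!)\ldots(\!(t_m)\!)$ for every $m$.
\end{ex}

Let $K$ have a single real place $\lambda$, with valuation ring $\mathcal{O}$, and let $F/K$ be a field extension. For $x=(x_0,\ldots,x_m)\in F^{m+1}\setminus\{0\}$, let $Y(x)\subseteq\mathbb{P}^m(\mathbb{C})$ be the set of common zeros of the polynomials $\lambda(G)$, where $G\in\mathcal{O}[X_0,\ldots,X_m]$ is homogeneous and $G(x)=0$. A place $\zeta:F\to\mathbb{C}\cup\{\infty\}$ defines a point $\zeta[x]\in\mathbb{P}^m(\mathbb{C})$, obtained by dividing $x$ by a coordinate of minimal value and applying $\zeta$. If $\zeta$ extends $\lambda$, then $\zeta[x]\in Y(x)$.

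\begin{lem}\label{dimension}
If $F/K$ has transcendence degree $n$, then the complex algebraic set $Y(x)$ has dimension at most $n$.
\end{lem}
\begin{proof}
Any $n+2$ of the coordinates of $x$ satisfy a nontrivial homogeneous equation over $K$. We may scale it so that its coefficients lie in $\mathcal{O}$ and one of them equals $1$. Hence, on each irreducible component of the affine cone over $Y(x)$, any $n+2$ coordinate functions are algebraically dependent. So this cone has dimension at most $n+1$.
\end{proof}

\section{The Mordell function}

In this section $F$ is a real field.

\begin{prop}\label{binary}
Let $u_1,\ldots,u_k\in\mathsf{U}(F)$. There exists $\tau\in\mathsf{U}(F)$ such that the form $\la1,\tau\ra$ represents each of $u_1,\ldots,u_k$.
\end{prop}
\begin{proof}
We may assume that $k\geq 1$. The map
$$u\mapsto u'=\frac{4u}{(1+u)^2}=1-\Bigl(\frac{1-u}{1+u}\Bigr)^2$$
preserves square classes. For $u\in\mathsf{U}(F)$ we have $1-\varepsilon\preceq u'\preceq1$ for some rational number $0<\varepsilon<1$. Moreover, $1-\varepsilon\preceq u\preceq 1$ implies $1-\varepsilon^2\preceq u'\preceq 1$. By iterating the map, we may therefore assume that
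$$\bigl(1-\tfrac{1}{2k}\bigr)^2\preceq u_j\preceq 1\quad\text{for } 1\leq j\leq k.$$
We set
$$\tau=-\prod_{e\in\{\pm1\}^k}\bigl(k-1-e_1\sqrt{u_1}-\cdots-e_k\sqrt{u_k}\bigr).$$
This is a polynomial in $u_1,\ldots,u_k$ with integer coefficients, so $\tau\in F$. Consider any real closure of $F$, and take the positive square roots in it. The factor for $e=(1,\ldots,1)$ lies in $[-1,-\frac12]$, and every other factor lies in $[\frac12,2k]$. Hence $\tau\in\mathsf{U}(F)$.

Fix $j$. The product of the factors with $e_j=1$ has the form $a+b\sqrt{u_j}$ with $a,b\in\mathbb{Z}[u_1,\ldots,u_k]$, and the product of the remaining factors is $a-b\sqrt{u_j}$. Thus $u_jb^2=a^2+\tau$. Since $\tau$ is totally positive, $b\neq0$. Therefore $\la1,\tau\ra$ represents $u_j$.
\end{proof}

\begin{rem}
The boundedness hypothesis cannot be omitted. J.K.~Arason and A.~Pfister \cite[Satz 3]{AP77} found two sums of squares in $\mathbb{Q}(X)$ that are not both represented by any form $\la1,\tau\ra$ with $\tau$ totally positive. See \cite[Section 2]{AB26} for a discussion.
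\end{rem}

\begin{prop}\label{reduction}
Let $d\geq0$ and $m\geq 1$. Assume that $\mathsf{U}(F)\subseteq\mathsf{S}_m(F)$, and that every totally positive form over $F$ of dimension greater than $d$ represents an element of $\mathsf{U}(F)$. Then $g_F(r)\leq 2r+2d+m-1$ for all $r\geq1$.
\end{prop}
\begin{proof}
Let $\varphi$ be totally positive of dimension $r$. It is a subform of $N\times\la1\ra$ for some $N$, and its orthogonal complement is totally positive. Splitting off elements of $\mathsf{U}(F)$ from this complement, we obtain
$$\varphi\perp\nu\perp\la u_1,\ldots,u_k\ra\simeq N\times\la1\ra$$
with $\dim\nu\leq d$ and $u_1,\ldots,u_k\in\mathsf{U}(F)$. Let $\tau$ be as in Proposition \ref{binary}. Then $u_j\la1,\tau\ra\simeq\la1,\tau\ra$ for all $j$. We multiply the above isometry by $\la1,\tau\ra$ and cancel $k\times\la1,\tau\ra$. This gives
$$(\varphi\perp\nu)\otimes\la1,\tau\ra\simeq h\times\la1\ra\perp h\times\la\tau\ra,$$
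where $h=r+\dim\nu\leq r+d$. The left-hand side contains $\varphi$. Since $\tau\in\mathsf{S}_m(F)$, Lemma \ref{product} yields $\mu(\varphi)\leq h+(h+m-1)$.
\end{proof}

The next statement is an analogue of Serre's splitting theorem for projective modules, with the Pythagoras number in the role of the dimension.

\begin{prop}\label{splitting}
Every totally positive form over $F$ of dimension greater than $p(F)$ represents an element of $\mathsf{U}(F)$.
\end{prop}
\begin{proof}
Let $p=p(F)$. We first observe that every $x\in F^{p+1}$ is orthogonal to some $z\in F^{p+1}$ with $|z|^2=1$. Indeed, there is $y\in F^p\times\{0\}$ with $|y|^2=|x|^2$. If $y=x$, we take for $z$ the last standard basis vector. Otherwise we take its image under the reflection along $x-y$, which maps $y$ to $x$.

Now let $\varphi$ be totally positive of dimension $r>p$. We realize $\varphi$ as the restriction of $x\mapsto|x|^2$ to a subspace $V\subseteq F^N$. Let $P$ be the matrix of the orthogonal projection onto $V$. It is symmetric and idempotent of rank $r$, so its columns $v_1,\ldots,v_N\in V$ satisfy $v_i\cdot v_j=P_{ij}$. For $I\subseteq\{1,\ldots,N\}$ with $|I|=p+1$, let $P_I$ be the corresponding principal submatrix. In every real closure of $F$, the eigenvalues of $P_I$ lie in $[0,1]$, so each of them is at least $\det P_I$. Hence
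\begin{equation}\label{minor}
\det P_I\preceq\Bigl|\sum_{i\in I}z_iv_i\Bigr|^2\preceq1\quad\text{for all } z\in F^I \text{ with } |z|^2=1.
\end{equation}

We construct a vector $w\in V$, starting from $w=0$ and running once through all the sets $I$. At the step $I$, we choose $z\in F^I$ with $|z|^2=1$ orthogonal to $(w\cdot v_i)_{i\in I}$, and we add $\sum_{i\in I}z_iv_i$ to $w$. The added vector is orthogonal to $w$, so $|w|^2$ increases by the middle term of \eqref{minor}. The sum of all $\det P_I$ is the elementary symmetric function of degree $p+1$ in the eigenvalues of $P$, which is $\binom{r}{p+1}$. So the final vector satisfies
$$1\leq\binom{r}{p+1}\preceq|w|^2\preceq\binom{N}{p+1}.$$
Thus $|w|^2\in\mathsf{U}(F)$.
\end{proof}

\begin{thm}\label{main}
Let $F$ be a real field with $p(F)<\infty$. Then every totally positive form of dimension $r$ over $F$ is a sum of $2r+3p(F)-1$ squares of linear forms.
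\end{thm}
\begin{proof}
By Proposition \ref{splitting}, we can apply Proposition \ref{reduction} with $d=m=p(F)$.
\end{proof}

Passing to orthogonal complements turns this upper bound into a lower bound. The link with the length, and the inequality $g_F(r)\leq r+\ell(F)-1$, go back to \cite{BLOP}.

\begin{thm}\label{formula}
Let $F$ be a real field with $p(F)<\infty$, and let $c=3p(F)-1$. For all $r\geq1$ we have
$$r+\min\{r-c,\ \ell(F)-1\}\ \leq\ g_F(r)\ \leq\ r+\min\{r+c,\ \ell(F)-1\}.$$
\end{thm}
\begin{proof}
Suppose that $\varphi\perp\psi\simeq m\times\la1\ra$. By cancellation, $\mu(\varphi)=m$ holds if and only if $\psi$ does not represent $1$. In that case $\dim\psi\leq\ell(F)-1$. Together with Theorem \ref{main}, this gives the upper bound.

Let $k=\min\{r-c,\ell(F)-1\}$. Since $g_F(r)\geq r$, we may assume that $k\geq1$. As $k<\ell(F)$, there is a totally positive form $\psi$ of dimension $k$ that does not represent $1$. By Theorem \ref{main} we have $\mu(\psi)\leq2k+c\leq r+k$. Hence $\varphi\perp\psi\simeq(r+k)\times\la1\ra$ for some totally positive form $\varphi$ of dimension $r$, and $\mu(\varphi)=r+k$.
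\end{proof}

\begin{cor}\label{rate}
Let $F$ be a real field with $p(F)<\infty$. Then
$$\lim_{r\to\infty}\frac{g_F(r)}{r}=\begin{cases}1&\text{if }\ell(F)<\infty,\\ 2&\text{if }\ell(F)=\infty.\end{cases}$$
In the first case, the equality $g_F(r)=r+\ell(F)-1$ holds for $r\geq\ell(F)+3p(F)-2$ and fails for $r<\ell(F)-3p(F)$.
\end{cor}
\begin{proof}
This is immediate from Theorem \ref{formula}.
\end{proof}

\begin{ex}
The second case does occur. Let $F_0=\mathbb{R}(X_1,X_2,\ldots)$, let $F_{j+1}$ be the free compositum over $F_j$ of the function fields of the conics $X^2+Y^2=a$ with $a\in\mathsf{S}(F_j)$, and let $F=\bigcup_jF_j$. Every ordering of $F_j$ extends to $F_{j+1}$, so $F$ is real, and $p(F)\leq2$ by construction. The extensions $F_{j+1}(\sqrt{-1})/F_j(\sqrt{-1})$ are purely transcendental and hence preserve anisotropy. By Lemmas \ref{lower} and \ref{anisotropic}, we have $g_F(r)\geq2r-1$ for all $r$.
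\end{ex}

For a totally positive form $\varphi$, let $\delta(\varphi)$ be the least dimension of the anisotropic part of $\varphi\perp j\times\la-1\ra$, for $j\geq0$.

\begin{thm}\label{individual}
Let $F$ be a real field with $p(F)<\infty$, and let $\varphi$ be a totally positive form of dimension $r$ over $F$. Then
$$r+\delta(\varphi)\leq\mu(\varphi)\leq r+\delta(\varphi)+3p(F)-1.$$
\end{thm}
\begin{proof}
Taking $j=\mu(\varphi)$ shows that $\delta(\varphi)\leq\mu(\varphi)-r$. Now let $j$ realize $\delta(\varphi)$. If $\alpha$ and $\beta$ are anisotropic forms and $\alpha\perp-\beta$ is isotropic, then they represent a common nonzero element. Applying this repeatedly, we obtain $\varphi\simeq\rho\perp\varphi_1$ and $j\times\la1\ra\simeq\rho\perp\varphi_2$ with $\dim\varphi_1+\dim\varphi_2=\delta(\varphi)$. Since $\rho$ is a sum of $j$ squares, Theorem \ref{main} gives $\mu(\varphi)\leq j+2\dim\varphi_1+3p(F)-1$. Finally, $j+2\dim\varphi_1=r+\delta(\varphi)$.
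\end{proof}

\section{Function fields}\label{secfunction}

In this section $K$ is a real field with a single real place $\lambda$ and with $p(K)<\infty$. We denote by $\mathcal{O}$ the valuation ring of $\lambda$, and by $q$ the least even integer with $q\geq p(K)$. We verify the two hypotheses of Proposition \ref{reduction} for real extensions of $K$, with constants that are linear in the transcendence degree. We use the basic properties of the dimension of semialgebraic sets \cite[Section 2.8]{BCR}. In particular, a semialgebraic subset of $\mathbb{R}^N$ of dimension less than $N$ does not contain $\mathbb{Q}^N$.

\begin{prop}\label{splittingff}
Let $F/K$ be a real extension of transcendence degree $n$. Every totally positive form over $F$ of dimension $r>n$ represents an element of $\mathsf{U}(F)$.
\end{prop}
\begin{proof}
We realize the form on a subspace $V\subseteq F^N$, and we let $P$ be the matrix of the orthogonal projection onto $V$. Let $x$ be the tuple consisting of $1$ and the entries of $P$, and let $W$ be the set of real $N\times N$ matrices $Q$ with $(1:Q)\in Y(x)$. By Lemma \ref{dimension}, $W$ is a real algebraic set of dimension at most $n$. Its elements are symmetric idempotent matrices of trace $r$, so $W$ is compact.

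The union of the kernels of the matrices in $W$ has dimension at most $n+N-r<N$. We choose $w\in\mathbb{Q}^N$ outside this union. By compactness there is a rational number $\varepsilon>0$ with $|Qw|^2>\varepsilon$ for all $Q\in W$.

Consider an ordering of $F$ with associated place $\zeta$. Then $\zeta$ extends $\lambda$. The entries of $P$ lie between $-1$ and $1$, so $\zeta(P)$ is defined and belongs to $W$. Hence $|Pw|^2>\varepsilon$ for this ordering. Therefore $\varepsilon\preceq|Pw|^2\preceq|w|^2$, and $Pw\in V$.
\end{proof}

For $N\geq0$, let $R_N$ be the $\mathcal{O}$-subalgebra of $K(T_1,\ldots,T_N)$ generated by
$$A_j=\frac{1-T_j^2}{1+T_j^2}\quad\text{and}\quad B_j=\frac{2T_j}{1+T_j^2}\qquad(1\leq j\leq N).$$
Applying $\lambda$ to the coefficients of $f\in R_N$, we obtain a continuous real function $\overline{f}$ on the torus $\mathbb{T}^N=(\mathbb{R}\cup\{\infty\})^N$.

The proof of the next statement uses, as in the Fej\'er--Riesz Theorem, that a positive real polynomial in one variable has a distinguished representation as a sum of two squares, given by its roots in the upper half-plane. This representation plays the role that the positive square roots played in Proposition \ref{binary}.

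\begin{prop}\label{torus}
Let $f\in R_N$ be such that $\overline{f}>0$ on $\mathbb{T}^N$. Then $f$ is a sum of $2N+q$ squares in $K(T_1,\ldots,T_N)$.
\end{prop}
\begin{proof}
We use induction on $N$. For $N=0$ we have $f\in\mathsf{S}(K)=\mathsf{S}_q(K)$. Let $N\geq1$, $E=K(T_1,\ldots,T_{N-1})$ and $T=T_N$. For some $e\geq1$ we can write $f=h/(1+T^2)^e$, where $h\in R_{N-1}[T]$ has degree at most $2e$. Let $c$ be the coefficient of $T^{2e}$ in $h$. For $b\in\mathbb{T}^{N-1}$ we have $\overline{c}(b)=\overline{f}(b,\infty)>0$. Hence the specialization $h_b\in\mathbb{R}[T]$ of $h$ has degree $2e$, and it has no real root.

Write $h=c\prod_{j=1}^{2e}(T-\theta_j)$ over an algebraic closure of $E$, and fix $\gamma=\sqrt{c}$ and $i=\sqrt{-1}$. Let $\Lambda$ be the set of pairs $(J,\varepsilon)$, where $J\subseteq\{1,\ldots,2e\}$, $|J|=e$ and $\varepsilon=\pm1$. We write $J'$ for the complement of $J$, and we set
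$$\eta_{J,\varepsilon}=\varepsilon\gamma-i\sum_{j\in J}\theta_j+i\sum_{j\in J'}\theta_j,\qquad\Phi_h(U)=\prod_{(J,\varepsilon)\in\Lambda}(U-\eta_{J,\varepsilon}).$$
This product is symmetric in the $\theta_j$ and invariant under changing the sign of $\gamma$ or of $i$. So its coefficients are universal integer polynomials in $c$ and the coefficients of $h/c$. In particular, $\Phi_h$ specializes at $b$ to $\Phi_{h_b}\in\mathbb{R}[U]$.

\smallskip
We first find a value of $\Phi_h$ that is negative on $\mathbb{T}^{N-1}$. For $b\in\mathbb{T}^{N-1}$, let $z_1,\ldots,z_{2e}\in\mathbb{C}$ be the roots of $h_b$, and set
$$M(b)=\sqrt{\overline{c}(b)}+\sum_{j=1}^{2e}|\mathrm{Im}\,z_j|,\qquad \Delta(b)=\min\Bigl\{\sqrt{\overline{c}(b)},\,|\mathrm{Im}\,z_1|,\ldots,|\mathrm{Im}\,z_{2e}|\Bigr\}.$$
These are continuous positive functions of $b$. The root of $\Phi_{h_b}$ indexed by $(J,\varepsilon)$ has real part $\varepsilon\sqrt{\overline{c}(b)}+\sum_{J}\mathrm{Im}\,z_j-\sum_{J'}\mathrm{Im}\,z_j$. If $\varepsilon=1$ and $J$ indexes the roots in the upper half-plane, this root equals $M(b)$. For every other pair, its real part is at most $M(b)-\Delta(b)$.

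By the Stone--Weierstrass Theorem, there is a polynomial $u$ with rational coefficients in the $A_j,B_j$ for $j<N$ such that $M-\Delta<\overline{u}<M$ on $\mathbb{T}^{N-1}$. The monic real polynomial $\Phi_{h_b}$ then has exactly one root in $[\overline{u}(b),\infty)$, namely the simple root $M(b)$. So $\Phi_{h_b}(\overline{u}(b))<0$. For large $k$, the element
$$\tau=-c^{2k}\,\Phi_h(u)$$
lies in $R_{N-1}$, and $\overline{\tau}>0$ on $\mathbb{T}^{N-1}$. By the induction hypothesis, $\tau\in\mathsf{S}_{2N-2+q}(E)$.

\smallskip
We now show that $\la1,1,\tau,\tau\ra$ represents $h$ over $E(T)$. Let $\pi=\la1,1\ra\otimes\la1,-h\ra$, and let $G$ be the Galois group of $E(i,\gamma,\theta_1,\ldots,\theta_{2e})/E$. Treating the irreducible factors of $h$ one at a time, repeated factors included, we let $G$ act on $\{1,\ldots,2e\}$ in such a way that $\sigma(\theta_j)=\theta_{\sigma j}$. Then $G$ acts on $\Lambda$ by
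$$\sigma(J,\varepsilon)=\begin{cases}(\sigma J,\ \varepsilon\sigma(\gamma)/\gamma)&\text{if }\sigma(i)=i,\\ (\sigma J',\ \varepsilon\sigma(\gamma)/\gamma)&\text{if }\sigma(i)=-i,\end{cases}$$
and we have $\sigma(\eta_{J,\varepsilon})=\eta_{\sigma(J,\varepsilon)}$.

Fix $(J,\varepsilon)\in\Lambda$, and let $L$ be the fixed field of its stabilizer. With $h_J=\prod_{j\in J}(T-\theta_j)$ we have
$$h=\Bigl(\gamma\,\frac{h_J+h_{J'}}{2}\Bigr)^2+\Bigl(\gamma\,\frac{h_J-h_{J'}}{2i}\Bigr)^2,$$
and both polynomials in parentheses lie in $L[T]$. Hence $\pi$ is hyperbolic over $L(T)$. In particular, $u-\eta_{J,\varepsilon}\in L$, which is nonzero because $\tau\neq0$, is a similarity factor of $\pi_{L(T)}$. By Scharlau's Norm Principle, $N_{L/E}(u-\eta_{J,\varepsilon})$ is a similarity factor of $\pi$.

The product of these norms over a set of representatives of the orbits in $\Lambda$ is $\Phi_h(u)$. Therefore $-\tau\pi\simeq\pi$. This means that $\la1,1,\tau,\tau\ra\otimes\la1,-h\ra$ is hyperbolic, and so $\la1,1,\tau,\tau\ra$ represents $h$.

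Since $2N-2+q$ is even, it follows that $h\in\mathsf{S}_{2N+q}(E(T))$. The same holds for $f$, as $(1+T^2)^{-e}$ is a sum of two squares.
\end{proof}

\begin{prop}\label{units}
Let $F/K$ be a real extension of transcendence degree $n$. Then $\mathsf{U}(F)\subseteq\mathsf{S}_{4n+4+q}(F)$.
\end{prop}
\begin{proof}
Let $\tau\in\mathsf{U}(F)$. For some integer $C\geq2$ we can write
$$\tau-C^{-1}=x_1^2+\cdots+x_k^2,\qquad C-\tau=x_{k+1}^2+\cdots+x_m^2$$
with $x_1,\ldots,x_m\in F$. Let $x=(1,x_1,\ldots,x_m)$ and $Y'=Y(x)\setminus\mathbb{P}^m(\mathbb{R})$. By Lemma \ref{dimension}, $Y'$ is a semialgebraic set of real dimension at most $2n$.

For $y\in Y'$, let $D_y\subseteq\mathbb{R}^{2m+2}$ be the set of pairs $(L,L')$ of real linear forms in $m+1$ variables such that $L(y)$ and $L'(y)$ are linearly dependent over $\mathbb{R}$. This is a proper algebraic subset, because $y$ is not a real point. Hence the semialgebraic set $\bigcup_{y\in Y'}(D_y)^{2n+1}$ has dimension at most
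$$2n+(2n+1)(2m+1)<(2n+1)(2m+2).$$
Moreover, the linear forms over $\mathbb{Q}$ that vanish at $x$ lie in a proper subspace. So we can choose linear forms $L_j,L_j'$ over $\mathbb{Q}$, for $1\leq j\leq2n+1$, such that $L_j'(x)\neq0$ for all $j$, and such that for every $y\in Y'$ there is a $j$ with $L_j'(y)\neq 0$ and $L_j(y)/L_j'(y)\in\mathbb{C}\setminus\mathbb{R}$.

Let $N=2n+2$. We set $t_j=L_j(x)/L_j'(x)$ for $j<N$, and $t_N=\tau$. Since $F$ is real, $T_j\mapsto t_j$ defines a homomorphism of $\mathcal{O}$-algebras $\alpha:R_N\to F$. Let $Z\subseteq\mathbb{T}^N$ be the set of common zeros of the functions $\overline{g}$ with $g\in\ker\alpha$.

We claim that $\overline{B_N}>0$ on $Z$. Let $b=(b_1,\ldots,b_N)\in Z$. Evaluation at $b$ induces a homomorphism $\alpha(R_N)\to\mathbb{R}$. By Chevalley's Extension Theorem, it extends to a place $\zeta:F\to\mathbb{C}\cup\{\infty\}$. This place agrees with $\lambda$ on $\mathcal{O}$, and hence on $K$. The identities $1+A_j=2/(1+T_j^2)$ and $(1+A_j)T_j=B_j$ show that $\zeta(t_j)=b_j\in\mathbb{R}\cup\{\infty\}$ for all $j$. By the choice of the linear forms, the point $y=\zeta[x]\in Y(x)$ does not lie in $Y'$, so it is real. It satisfies
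$$y_1^2+\cdots+y_m^2=(C-C^{-1})\,y_0^2,$$
whence $y_0\neq0$. Thus $\zeta(x_1),\ldots,\zeta(x_m)$ are real numbers, and $C^{-1}\leq b_N=\zeta(\tau)\leq C$. This proves the claim.

The compact subset of $\mathbb{T}^N$ on which $\overline{B_N}\leq0$ is therefore disjoint from $Z$. So there are $g_1,\ldots,g_s\in\ker\alpha$ and a positive integer $a$ such that $f=B_N+a(g_1^2+\cdots+g_s^2)$ satisfies $\overline{f}>0$ on $\mathbb{T}^N$. By Proposition \ref{torus}, $f$ is a sum of $2N+q$ squares in $K(T_1,\ldots,T_N)$. We clear its denominator by an even power of $\prod_j(1+T_j^2)$ and apply the Substitution Principle over $F$. This gives
$$\frac{2\tau}{1+\tau^2}=\alpha(f)\in\mathsf{S}_{2N+q}(F).$$
Multiplying by $(1+\tau^2)/2\in\mathsf{S}_2(F)$, we conclude that $\tau\in\mathsf{S}_{4n+4+q}(F)$.
\end{proof}

\begin{thm}\label{functionfields}
Let $F/K$ be a finitely generated real extension of transcendence degree $n$. Then
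$$g_F(r)\leq2r+6n+q+3\quad\text{for all } r\geq1,$$
and $g_F(r)\geq2r-1$ for $1\leq r\leq2^n$. In particular, if $K$ carries a henselian valuation with euclidean residue field, then $g_F(r)\leq2r+6n+5$.
\end{thm}
\begin{proof}
By Propositions \ref{splittingff} and \ref{units}, we can apply Proposition \ref{reduction} with $d=n$ and $m=4n+4+q$. This gives the upper bound. For the lower bound, we apply Lemma \ref{lower} to an $r$-dimensional subform of the form in Lemma \ref{anisotropic}. In the henselian case $q=2$, by Example \ref{bases}.
\end{proof}

\begin{cor}\label{matrices}
Let $S$ be a symmetric $r\times r$ matrix over $\mathbb{R}[X_1,\ldots,X_n]$ that is positive semidefinite at every point of $\mathbb{R}^n$. Then $S=Q^{t}Q$ for some matrix $Q$ over $\mathbb{R}(X_1,\ldots,X_n)$ with $2r+6n+5$ rows. If $r\geq6n+5$, then
$$S=Q_1^tQ_1+Q_2^tQ_2+Q_3^tQ_3$$
for some $r\times r$ matrices $Q_1,Q_2,Q_3$ over $\mathbb{R}(X_1,\ldots,X_n)$.
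\end{cor}
\begin{proof}
The entries of a diagonalization of $S$ are nonnegative on a dense subset of $\mathbb{R}^n$, so they are sums of squares by Artin's Theorem. We apply Theorem \ref{functionfields} to the regular part of $S$. For the second statement, we add zero rows to $Q$ until it has $3r$ rows, and we cut it into three square blocks.
\end{proof}

\begin{ex}
We show that three cannot be replaced by two in Corollary \ref{matrices}. Let $r$ be odd with $6n+5\leq r\leq2^{n-2}$. Such an $r$ exists for every $n\geq8$. Let $f=1+X_1^2+X_2^2$, and let $\varphi$ consist of $r$ of the diagonal entries of $\bigotimes_{j=3}^n\la1,1+X_j^2\ra$. Suppose that the diagonal matrix of $f\varphi$ equals $Q_1^tQ_1+Q_2^tQ_2$. Then $f\varphi\perp\psi\simeq2r\times\la1\ra$ for some diagonal form $\psi$ of dimension $r$.

Let $v$ be the $f$-adic valuation. Its residue field is $\kappa_v=k(X_3,\ldots,X_n)$, where $k$ is the function field of the conic $f=0$. By Lemma \ref{anisotropic}, $\varphi$ is anisotropic over $\kappa_v$. Comparing second residue forms, we see that all $r$ entries of $\psi$ have odd value. Comparing first residue forms, we then find that $2r\times\la1\ra$ is hyperbolic over $\kappa_v$. This is impossible, because $\kappa_v$ has level $2$ and $r$ is odd.
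\end{ex}

The coefficient $2$ of $r$ in Theorems \ref{main} and \ref{functionfields} is optimal. The additive terms have the right order of magnitude, since $g_F(1)=p(F)$, and since $p(F)>n$ for a real function field in $n$ variables, by a theorem of D.~Grimm \cite{Gr15}. We do not know their best coefficients.

\begin{qu}
Is there a constant $c$ such that $g_F(r)\leq2r+2n+c$ for all $r,n\geq 1$ and every real function field $F$ in $n$ variables over $\mathbb{R}$?
\end{qu}

\end{document}
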